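\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\def\bbp{\mathbb P}
\def\bbc{\mathbb C}
\def\eps{\varepsilon}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title[Shimura families of hypersurfaces]
{On the non-existence of Shimura families of hypersurfaces of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
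Let $f:X\to B$ be a non-isotrivial family of smooth complex hypersurfaces of dimension $n\geq 1$ and degree $d$.
We prove that $f$ is not a Shimura family if $d\geq d_0(n)$. This is the analogue of the Coleman--Oort conjecture
for hypersurfaces of arbitrary dimension. We also prove that the algebraic monodromy group of $f$
has dimension at least $c(n)\log d/\log\log d$.
\end{abstract}

\maketitle

\section{Introduction}
Let $f:X\to B$ be a family of smooth hypersurfaces of degree $d$ in $\bbp^{n+1}$, $n\geq1$, over a smooth connected
complex quasi-projective variety. Locally on $B$ it is given by a form of degree $d$ with holomorphic coefficients.
We call $f$ isotrivial if all its fibers are projectively equivalent.
Denote by $G_f$ the identity component of the Zariski closure of the monodromy group on the primitive $n$-th cohomology.
The period map, lifted to the universal cover of $B$, takes its values in a single orbit $D_f$ of $G_f(\mathbb R)^+$.
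We call $f$ a \emph{Shimura family} if this map to $D_f$ is a submersion at some point.
Families whose period map dominates a Shimura variety, or a weakly special subvariety of one, are of this kind.
We are interested in the pairs $(n,d)$ for which non-isotrivial Shimura families exist.

The corresponding problem for curves is the Coleman--Oort conjecture. It predicts that, in large genus, no Shimura subvariety
of positive dimension is generically contained in the Torelli locus (cf. \cite{MO13}).
It is closely tied to the number $s_{nc}$ of fibers with non-compact Jacobians in a non-isotrivial semi-stable family of curves over $\bbp^1$.
Viehweg and Zuo \cite{VZ04} showed that $s_{nc}\geq4$, with equality only for Shimura families.
Lu, Tan, Xu and Zuo \cite{LTXZ} excluded equality in genus $g\geq5$ by means of Miyaoka's inequality,
and Lu and Zuo \cite{LZ19} excluded several classes of Shimura curves by related methods.
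A recent preprint of Chen \cite{Ch26} gives a proof of the Coleman--Oort conjecture for $g\geq1000$.

Much less is known for $n\geq2$, where the inequalities for fibered surfaces are not available.
Viehweg and Zuo \cite{VZ05} constructed a Shimura family of quintic threefolds, and hence infinitely many
quintic threefolds with complex multiplication. In the opposite direction, the work of Baldi, Klingler and Ullmo \cite{BKU}
implies that for $n\geq 2$ and large $d$ the positive-dimensional special subvarieties of Shimura type are not Zariski dense
in the moduli space of hypersurfaces. This leaves open whether there are any.

\begin{question}\label{question}
Given $n$, is every Shimura family of smooth hypersurfaces of degree $d$ in $\bbp^{n+1}$ isotrivial once $d$ is large?
\end{question}

Our first result answers this in every dimension.

\begin{theorem}\label{thm1}
For every $n\geq1$ there is an integer $d_0(n)$ such that for $d\geq d_0(n)$ there is no non-isotrivial Shimura family
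of smooth hypersurfaces of degree $d$ in $\bbp^{n+1}$.
\end{theorem}

\begin{remarks}
(i). The theorem makes the Arakelov inequality strict for hypersurfaces of large degree, even if one counts only the $s_{nc}$ fibers
with infinite local monodromy (Corollary \ref{corarakelov}). For instance, a non-isotrivial semi-stable family over $\bbp^1$ of surfaces of large degree
in $\bbp^3$ has $s_{nc}\geq4$. This is a two-dimensional counterpart of the bound in \cite{LTXZ}.
Strict inequalities in which all singular fibers are counted were obtained in \cite{VZ06,LYZ,HLZ}.

(ii). Combined with the Andr\'e--Oort conjecture for variations of Hodge structure, the theorem implies that only finitely many
smooth hypersurfaces of a given degree $d\geq d_0(n)$ have complex multiplication (Corollary \ref{corcm}). That corollary is the only conditional statement in the paper.

(iii). The constant $d_0(n)$ is effective but very large. The method does not reach the Calabi--Yau case $d=n+2$, and for $n=1$ it applies to plane curves only.
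\end{remarks}

Theorem \ref{thm1} says that the periods cannot fill out $D_f$. One can also ask whether they can lie in a small domain
without filling it. Our second result rules this out, with no assumption on the base or on the degenerations of the family.

\begin{theorem}\label{thm2}
For every $n\geq 1$ there is a constant $c(n)>0$ such that every non-isotrivial family of smooth hypersurfaces
of degree $d\geq d_0(n)$ in $\bbp^{n+1}$ satisfies
$$\dim G_f\;\geq\;\dim_{\bbc} D_f\;\geq\; c(n)\,\frac{\log d}{\log\log d}.$$
\end{theorem}

Both theorems come from a local statement. For a family over a disc $\Delta$, identify the primitive cohomology groups
of the fibers $X_t$ with a fixed vector space $H$. If $H=H'\oplus H''$ and $H^{n,0}(X_t)$ is the graph of a linear map
$\Omega(t):H'\to H''$ for every $t$, we call $\Omega$ a \emph{normalized period matrix}.

\begin{theorem}\label{thm3}
Consider a non-isotrivial holomorphic family of smooth hypersurfaces of degree $d$ in $\bbp^{n+1}$ over $\Delta$.
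Suppose that there are holomorphic functions $\zeta_1,\dots,\zeta_m$ on $\Delta$, $m\geq1$, such that all entries of a normalized period matrix
are polynomials of degree at most $n$ in $\zeta_1,\dots,\zeta_m$ with constant coefficients. Then
$$d\leq (2m)^{Cm},$$
where $C$ depends only on $n$.
\end{theorem}

\begin{remarks}
(i). The proof has three steps. By hypothesis, very many sections of the Hodge bundle satisfy one scalar differential equation.
We twist the cohomology by a power $x_1^s$ of a coordinate and let $s\to\infty$, which turns the differential equation into a linear recurrence
at the critical points of $x_1$. Next we deduce from this recurrence that the Kodaira--Spencer class is annihilated in the Jacobian ring by a form
whose degree is small compared with $d$. Finally we show that such a form is incompatible with the hypothesis.

(ii). Several ingredients are borrowed. Twists by rank one local systems are used to study hypersurfaces in \cite{LS}.
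Sending a twisting parameter to infinity is the idea of Thomas' proof that periodic Schr\"odinger operators have no eigenvalues \cite{Th73}.
Lemma \ref{lemmafolner} is the usual F\o lner argument, and Gorenstein quotients of the Jacobian ring with small Hilbert function
are familiar from Otwinowska's work on Noether--Lefschetz loci \cite{Ot02}.
\end{remarks}

Section \ref{sectionpre} collects what we need about hypersurfaces. Theorem \ref{thm3} is proved in Section \ref{sectionlocal}.
Theorems \ref{thm1} and \ref{thm2} and the two corollaries are deduced in Section \ref{sectionglobal}.

\section{Preliminaries}\label{sectionpre}
We fix the notation and recall some standard facts, for which general references are \cite{Gr69} and \cite[Chapters 2 and 6]{Vo03}.

The integer $n\geq1$ is fixed. The constants implicit in $O(\cdot)$, $\ll$ and $\gg$ depend only on $n$, and
$d$ is always assumed to exceed a constant depending only on $n$.
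Let $S=\bbc[x_0,\dots,x_{n+1}]$ and $\partial_i=\partial/\partial x_i$. Put
$$h(a)=\dim S_a,\qquad k=d-n-2,\qquad p=h(k).$$
Then $h(a)\gg a^{n+1}$ for $a\geq0$, and $d^{n+1}\ll p\ll d^{n+1}$. Moreover,
\begin{equation}\label{eqnhilbert}
\begin{aligned}
h(a')-h(a)&\ll (a'-a)\,d^n&&\text{if }0\leq a\leq a'\leq 2d,\\
h(a')-h(a)&\gg (a'-a)\,d^n&&\text{if }d/2\leq a\leq a'.
\end{aligned}
\end{equation}

A family over the disc $\Delta$ is given by a form $F=F(x,t)$ of degree $d$. We write $\dot F=\partial F/\partial t$ and
$$J=(\partial_0F,\dots,\partial_{n+1}F),\qquad I=(J:\dot F)=\{P:\ P\dot F\in J\}.$$
The ideals $J$ and $I$ depend on $t$. The space $J_d$ is the tangent space to the $\mathrm{GL}_{n+2}$-orbit of $F$, so
the family is non-isotrivial exactly when $\dot F\notin J$ for general $t$.

The residue map identifies $H^{n+1}(\bbp^{n+1}\setminus X_t,\bbc)$ with $H$, and the Gauss--Manin connection $\nabla$ is given by
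differentiating rational forms with respect to $t$. Let $\omega=\sum_i(-1)^ix_i\,dx_0\cdots\widehat{dx_i}\cdots dx_{n+1}$.

\begin{theorem}[{\cite[\S\S\,4, 8]{Gr69}}]\label{thmgriffiths}
For every $t\in\Delta$ the following hold.

{\rm (i)} The map $P\mapsto[P\omega/F]$ is an isomorphism from $S_k$ to $H^{n,0}(X_t)$.

{\rm (ii)} For $P\in S_{k+d}$, the class $[P\omega/F^2]$ lies in $H^{n,0}(X_t)$ if and only if $P\in J$.
If $P=\sum B_i\partial_iF$, this class equals $[(\sum\partial_iB_i)\,\omega/F]$.

{\rm (iii)} For $j\geq1$, the cokernel of the exterior derivative
$$H^0\big(\Omega^n_{\bbp^{n+1}}(jX_t)\big)\longrightarrow H^0\big(\Omega^{n+1}_{\bbp^{n+1}}((j+1)X_t)\big)$$
maps isomorphically onto the step $\mathrm{Fil}^{n-j}H$ of the Hodge filtration.
\end{theorem}

By (i) we regard a form $P$ of degree $k$ depending on $t$ as a section of the Hodge bundle $H^{n,0}$.
By (ii), $\nabla P$ is again a section of $H^{n,0}$ if and only if $P\in I$, and
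\begin{equation}\label{eqnGM}
\nabla P=\dot P-\sum_i\partial_iB_i\qquad\text{if}\quad P\dot F=\sum_iB_i\,\partial_iF.
\end{equation}

A graded Artinian quotient $A$ of $S$ is Gorenstein of socle degree $\tau$ if $A_\tau\cong\bbc$ is its last non-zero piece
and all the pairings $A_a\times A_{\tau-a}\to A_\tau$ are perfect.
By Macaulay's theorem, this holds for the quotient by $n+2$ forms of degrees $d_i$ without a common zero in $\bbp^{n+1}$, with $\tau=\sum(d_i-1)$.
Consequently, if $\dot F\notin J$, then $S/I$ is Gorenstein of socle degree $(n+2)(d-2)-d$.

\begin{lemma}\label{lemmagorenstein}
Let $A$ be Gorenstein of socle degree $\tau$, and let $\ell_0,\dots,\ell_{n+1}$ be a basis of $S_1$.
If $r\geq1$ and $a+(n+2)r\leq\tau$, then the map $A_a\to A_{a+r}^{\oplus(n+2)}$, $P\mapsto(\ell_i^rP)_i$, is injective.
\end{lemma}
\begin{proof}
The ideal $(\ell_0^r,\dots,\ell_{n+1}^r)$ contains $S_{\tau-a}$. So an element of the kernel pairs to zero with $A_{\tau-a}$.
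\end{proof}

\begin{lemma}\label{lemmapencil}
Fix $t\in \Delta$. After a linear change of coordinates, the scheme
$$\Gamma=\{F=\partial_2F=\dots=\partial_{n+1}F=0\}\subseteq\bbp^{n+1}$$
is finite and reduced, and $x_0x_1\partial_1F$ vanishes nowhere on it.
Its points are non-degenerate critical points of $x_1/x_0$ on $X_t$.
\end{lemma}
\begin{proof}
The scheme $\Gamma$ is the inverse image of the pencil $\langle x_0,x_1\rangle$ under the Gauss map of $X_t$.
For a general pencil it is finite and reduced by Bertini's theorem, and the axis $x_0=x_1=0$ is transversal to $X_t$, hence disjoint from $\Gamma$.
Choose the basis $x_0,x_1$ of the pencil so that neither vanishes at a point of $\Gamma$.
On $\Gamma$ we have $x_0\partial_0F+x_1\partial_1F=0$, so $\partial_1F\neq0$ because $X_t$ is smooth.
In the chart $x_0=1$, the functions $x_2,\dots,x_{n+1}$ are therefore local coordinates on $X_t$ at each point of $\Gamma$.
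The partial derivatives of $x_1$ in these coordinates are $-\partial_iF/\partial_1F$, and the last assertion follows since $\Gamma$ is reduced.
\end{proof}

As $\Gamma$ is a reduced complete intersection, the ideal of all forms vanishing on it is
\begin{equation}\label{eqnIGamma}
I_\Gamma=(F,\partial_2F,\dots,\partial_{n+1}F)\subseteq J.
\end{equation}
In particular, no non-zero form of degree $k$ vanishes on $\Gamma$.

\section{Upper bound for $d$ in terms of the periods}\label{sectionlocal}
In this section we prove Theorem \ref{thm3}. Sections \ref{sectionrec} and \ref{sectionsmall} produce a form of small degree in $I$,
and Section \ref{sectionlarge} bounds the degree of any such form from below. The two estimates are compared in Section \ref{sectionpf}.

\subsection{From a differential equation to a recurrence}\label{sectionrec}
Let $L=\partial_t^j+c_1(t)\partial_t^{j-1}+\dots+c_j(t)$ be a scalar differential operator. It acts on $H$-valued functions coordinatewise.
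We denote by $\mathcal K(L)$ the $\bbc$-vector space of holomorphic sections of $H^{n,0}$ which it annihilates.

\begin{lemma}\label{lemmafolner}
Assume the hypothesis of Theorem {\rm\ref{thm3}}, and let $0<\eps<1$. On a suitable smaller disc there is an operator $L$ as above,
with holomorphic coefficients and of order $1\leq j\leq(3n^2m^2/\eps^2)^m$, such that
$$\dim\mathcal K(L)\geq(1-\eps)jp.$$
\end{lemma}
\begin{proof}
Let $\mathcal P_i$ be the space of functions which are polynomials of degree at most $ni$ in $\zeta_1,\dots,\zeta_m$.
For $i_0=\lceil nm^2/\eps^2\rceil$ we have
$$\dim\mathcal P_{i_0}\leq(ni_0+1)^m\leq \exp(m\sqrt{ni_0})\leq\exp(\eps i_0).$$
Hence $\dim\mathcal P_{i-1}\geq(1-\eps)\dim\mathcal P_i$ for some $1\leq i\leq i_0$. Put $j=\dim\mathcal P_i$.
On a disc where the Wronskian of $\mathcal P_i$ has no zeros, $\mathcal P_i$ is the solution space of a monic operator $L$ of order $j$.
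The sections $\phi\cdot(\xi,\Omega\xi)$ with $\phi\in\mathcal P_{i-1}$ and $\xi\in H'$ have all their coordinates in $\mathcal P_i$.
They span a subspace of $\mathcal K(L)$ of dimension $p\dim\mathcal P_{i-1}$.
\end{proof}

Until the end of Section \ref{sectionsmall} we work at one arbitrary point of the disc, which we call $t=0$.
We choose coordinates as in Lemma \ref{lemmapencil} at this point and set $x_0=1$.
Thus $S_a$ becomes the space of polynomials of degree at most $a$ in $x_1,\dots,x_{n+1}$,
and $S_k$ is a subspace of the ring $R$ of functions on $\Gamma$. Put
$$v=\frac{\dot F}{x_1\,\partial_1F}\bigg|_{t=0}\in R.$$
Let $\sigma$ be the shift of sequences. So for $P=(P_0,P_1,\dots)$ and $\Phi=\sum\Phi_i\lambda^i$ we have
$(\Phi(\sigma)P)_l=\sum\Phi_iP_{l+i}$, whenever the terms on the right are defined.

\begin{definition}
Fix $j\geq1$. For $M>j$ and a subspace $W\subseteq R$, let $E_M(W)$ be the space of sequences $P=(P_0,\dots,P_{M-1})$ in $W$ such that
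$$\big((\sigma-v)^jP\big)_l=0\qquad\text{for }0\leq l<M-j.$$
We write $E_M=E_M(S_k)$.
\end{definition}

Such a sequence is determined by its first $j$ terms. Hence
\begin{equation}\label{eqnupper}
\dim E_M(W)\leq j\dim W,\qquad \dim E_{2M}\leq\dim E_M.
\end{equation}

\begin{proposition}\label{proplimit}
Let $L$ be monic of order $j\geq1$ with holomorphic coefficients, and let $M>j$. Then
$$\dim E_M\geq\dim\mathcal K(L)-O\big(Mj^{n+1}d^{\,n+1/2}\big).$$
\end{proposition}
\begin{proof}
\emph{Step 1: twisting.} Let $P\in\mathcal K(L)$. The form $L(P\omega/F)$ is exact and has a pole of order at most $j+1$.
The map in Theorem \ref{thmgriffiths}(iii) has rank independent of $t$, so near $t=0$ a primitive can be chosen holomorphically in $t$.
In affine coordinates this reads
\begin{equation}\label{eqnexact}
L\Big(\frac PF\Big)=\sum_{i=1}^{n+1}\partial_i\Big(\frac{A_i}{F^j}\Big),\qquad A_i\in S_{jd}\otimes\bbc\{t\}.
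\end{equation}
Put $e=\lceil\sqrt d\,\rceil$ and $V=S_{k+e}\otimes\bbc[t]_{<M}$. For a scalar $s$, consider the equation
\begin{equation}\label{eqntwisted}
L\Big(\frac PF\Big)\equiv\sum_{i=1}^{n+1}\partial_i\Big(\frac{A_i}{F^j}\Big)+\frac{s}{x_1}\cdot\frac{A_1}{F^j}\pmod{t^{M-j}}
\end{equation}
in the unknowns $P\in V$ and $A_i\in S_{jd+e}\otimes\bbc[t]_{<M}$.
After multiplication by $x_1F^{j+1}$ it becomes a system $\alpha(P)=\beta_s(A)$ of $N\ll M(jd)^{n+1}$ linear equations.
Here $\alpha$ does not depend on $s$, and $\beta_s$ has degree at most one in $s$.
Let $V_s$ be the space of those $P$ for which a solution $A$ exists. Then
\begin{equation}\label{eqndimVs}
\dim V_s=\dim V-\rk(\alpha,\beta_s)+\rk\beta_s.
\end{equation}

Let $a\in\{0,1,\dots,e\}$. If $(P,A)$ satisfies \eqref{eqnexact}, then the truncation of $(x_1^aP,x_1^aA)$ satisfies \eqref{eqntwisted} with $s=-a$.
An element of $\mathcal K(L)$ is determined by its class modulo $t^j$. Therefore $\dim V_{-a}\geq\dim\mathcal K(L)$.

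Now let $s$ be an indeterminate, and extend scalars to $\bbc((1/s))$.
Choose a non-zero minor of $(\alpha,\beta_s)$ of maximal size. It is a polynomial in $s$ of degree at most $N$,
and its order at $s=-a$ is at least the drop in the rank of $(\alpha,\beta_s)$ there.
So for one of our $e+1$ values of $a$ this drop is at most $N/(e+1)$.
Since also $\rk\beta_s\geq\rk\beta_{-a}$, formula \eqref{eqndimVs} gives
\begin{equation}\label{eqngeneric}
\dim V_s\geq\dim\mathcal K(L)-\frac N{e+1}.
\end{equation}

\emph{Step 2: stationary phase.} Fix $q\in\Gamma$. By Lemma \ref{lemmapencil} and the Morse lemma with parameters,
there are coordinates $(w,u_1,\dots,u_n,t)$ on $\bbc^{n+1}\times\Delta$, centered at $(q,0)$, such that
$$w=F,\qquad \log x_1=\gamma(w,t)-\frac12\sum_iu_i^2.$$
Put $\gamma_0(t)=\gamma(0,t)$. Then $\exp\gamma_0(t)$ is the critical value of $x_1$ on $X_t$ near $q$.
Differentiating $F=0$ along the curve of critical points gives $\dot\gamma_0(0)=-v(q)$.
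For fixed $t$ write $dx_1\cdots dx_{n+1}=\mathcal J\,dw\,du_1\cdots du_n$, where $\mathcal J$ is a unit.
For a meromorphic germ $\phi$ at $(q,0)$ with poles only along $w=0$, define
$$\langle\phi\rangle=\Res_{w=0}\Big(\exp\big(s(\gamma-\gamma_0)\big)\,\mathcal G(\phi\mathcal J)\,dw\Big),
\qquad \mathcal G(\psi)=\Big[\exp\Big(\frac1{2s}\sum_i\partial_{u_i}^2\Big)\psi\Big]_{u=0}.$$
Since $w$ divides $\gamma-\gamma_0$, only finitely many terms of the first exponential contribute. So $\langle\phi\rangle\in\bbc[[t]]((1/s))$.
The bracket is $\bbc\{t\}$-linear, and we extend it linearly over $\bbc((1/s))$. We claim that
\begin{align}
\Big\langle\sum_i\partial_i\phi_i+\frac{s}{x_1}\phi_1\Big\rangle&=0,\label{eqnbr1}\\
\langle\partial_t\phi\rangle&=(\partial_t+s\dot\gamma_0)\langle\phi\rangle,\label{eqnbr2}
\end{align}
where $\partial_t\phi$ is taken with $x$ fixed.

The expression inside \eqref{eqnbr1} is $x_1^{-s}$ times the divergence of $x_1^s\sum\phi_i\partial_i$.
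In the new coordinates, its product with $\mathcal J$ therefore has the form
$$(\partial_w+s\,\partial_w\gamma)\psi_0+\sum_i(\partial_{u_i}-su_i)\psi_i.$$
The sum is annihilated by $\mathcal G$, because $s\,\mathcal G(u_i\psi)=\mathcal G(\partial_{u_i}\psi)$.
The first term contributes the residue of a derivative. This proves \eqref{eqnbr1}.
Next let $\partial_t'$ be the derivative with $(w,u)$ fixed. The vector field $\partial_t-\partial_t'$ is tangent to the slices $t=\mathrm{const}$.
By Cartan's formula applied to $x_1^s\phi\,dx_1\cdots dx_{n+1}$, the difference
$$\partial_t\phi-\mathcal J^{-1}(\partial'_t+s\,\partial'_t\gamma)(\phi\mathcal J)$$
is an expression of the kind in \eqref{eqnbr1}. The bracket of its second term is $(\partial_t+s\dot\gamma_0)\langle\phi\rangle$, which proves \eqref{eqnbr2}.

Applying the bracket to \eqref{eqntwisted}, we find for every $P\in V_s$ that
\begin{equation}\label{eqnode}
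\sum_{i=0}^jc_i(t)\,(\partial_t+s\dot\gamma_0)^{j-i}\,\langle P/F\rangle\equiv0\pmod{t^{M-j}},\qquad c_0=1.
\end{equation}

\emph{Step 3: the limit.} Put $\mathfrak o=\bbc[[1/s]]$ and $T=st$, and write the elements of $V_s$ as $P=\sum_{l<M}P_l\,T^l/l!$.
Those with all $P_l\in S_{k+e}\otimes\mathfrak o$ form a saturated submodule of $S_{k+e}^M\otimes\mathfrak o$.
Its reduction modulo $1/s$ is a subspace $\overline V\subseteq S_{k+e}^M$ with $\dim\overline V=\dim V_s$.

Take such a $P$, with reduction $(\overline P_l)$. Since $P_l/F$ has at most a simple pole along $w=0$, the series $\langle P_l/F\rangle$
lies in $\bbc[[t,1/s]]$, and its constant term is $\overline P_l(q)\mathcal J(q,0)$.
Substitute $t=T/s$ in \eqref{eqnode}, divide by $s^j$, and reduce modulo $1/s$. The result is
$$\big(\partial_T-v(q)\big)^j\sum_{l<M}\overline P_l(q)\frac{T^l}{l!}\equiv0\pmod{T^{M-j}}.$$
This holds for every $q\in\Gamma$, so $\overline V\cap S_k^M\subseteq E_M$.
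By \eqref{eqnhilbert}, $S_k^M$ has codimension $O(Med^n)$ in $S_{k+e}^M$. Together with \eqref{eqngeneric} this proves the proposition.
\end{proof}

\subsection{A form of small degree annihilating the Kodaira--Spencer class}\label{sectionsmall}
We shall use the following explicit version of the Jordan--Chevalley decomposition.
For a polynomial $\psi(x,\lambda)$ and $q\in\bbc^{n+1}$, write $\psi_q=\psi(q,\lambda)$.

\begin{lemma}\label{lemmajordan}
Let $\psi\in S_a[\lambda]$ have degree between $1$ and $\rho$ in $\lambda$, and be square-free over $\bbc(x_1,\dots,x_{n+1})$. Let $j\geq1$ and $a'=6j^2\rho a$.
Then there are $0\neq G\in S_{a'}$ and $\Theta\in S_{a'}[\lambda]$, with $\deg_\lambda\Theta\leq5j^2\rho$, such that
$$\Theta_q\equiv G(q)\,\lambda_0\pmod{(\lambda-\lambda_0)^j}\qquad\text{whenever }\ \psi_q(\lambda_0)=0.$$
\end{lemma}
\begin{proof}
Let $\psi'=\partial\psi/\partial\lambda$, and let $g\neq0$ be the resultant of $\psi'$ and $\psi^j$.
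It has degree at most $2j\rho a$. We have $g=\eta\psi'+\eta_1\psi^j$ for polynomials $\eta,\eta_1$, where $\deg_x\eta\leq(2j\rho-1)a$ and $\deg_\lambda\eta<j\rho$. Put
$$\Theta_0=(\psi')^{2j}\sum_{i=0}^{j-1}\frac{(-\psi)^i}{i!}\Big(\frac1{\psi'}\frac{\partial}{\partial\lambda}\Big)^i\lambda.$$
This is a polynomial in $\lambda$ of degree at most $2j\rho+1$, whose coefficients are homogeneous polynomials of degree $2j$ in those of $\psi$.
So $G=g^{2j+1}$ and $\Theta=g\,\eta^{2j}\Theta_0$ satisfy the degree bounds.

If $g(q)=0$, both sides of the congruence vanish. Otherwise $\lambda_0$ is a simple root of $\psi_q$.
Taylor's formula for the local inverse of $\psi_q$ shows that, at $q$, the sum in $\Theta_0$ is congruent to $\lambda_0$ modulo $(\lambda-\lambda_0)^j$.
Since $\eta_q\psi'_q\equiv g(q)$ to the same order, the congruence follows.
\end{proof}

\begin{proposition}\label{propsmall}
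Let $\eps>0$ be sufficiently small in terms of $n$, and let $d\geq1/\eps$. Put
$$\rho=\lceil j\eps^{-n-1}\rceil,\qquad M=\lceil8j^2\rho^2/\eps\rceil.$$
If $\dim E_{2M}\geq(1-2\eps)jp$, then at $t=0$ the ideal $I$ contains a non-zero form of degree $O\big(\eps^{1/(n+1)}d\big)$.
\end{proposition}
\begin{proof}
We may assume that $\dot F\notin J$. Put $r=\lceil\eps d\rceil$.

\emph{Step 1: divisibility.} Let $E$ be either $E_M$ or $E_{2M}$. In both cases $\dim E\geq(1-2\eps)jp$ by \eqref{eqnupper}.
We claim that, for every non-zero form $Q$ of degree $r$, the sequences all of whose terms lie in $QS_{k-r}$ form a subspace of codimension $O(\eps jp)$ in $E$.

By semicontinuity it is enough to treat a general $Q$, so we assume that $Q$ vanishes nowhere on $\Gamma$.
Choose a basis $\ell_0,\dots,\ell_{n+1}$ of $S_1$ with the same property, and put $\phi_i=Q/\ell_i^r\in R^\times$.
Both $S_k$ and $\phi_iS_k$ contain $QS_{k-r}$, so \eqref{eqnhilbert} gives
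$$\dim(S_k+\phi_iS_k)\leq2p-h(k-r)\leq(1+O(\eps))\,p.$$
Multiplication by $\phi_i$ preserves the recurrence. Hence \eqref{eqnupper}, applied to $W=S_k+\phi_iS_k$, gives $\dim(E+\phi_iE)\leq(1+O(\eps))jp$.
It follows that $E\cap\bigcap_i\phi_iE$ has codimension $O(\eps jp)$ in $E$.

Each term $P_l$ of a sequence in this intersection satisfies $\ell_i^rP_l\in(Q)+I_\Gamma$ for all $i$.
The ring $S/((Q)+I_\Gamma)$ is Gorenstein of socle degree $(d-1)+n(d-2)+(r-1)$, which is at least $k+(n+2)r$ since $\eps$ is small.
Lemma \ref{lemmagorenstein} gives $P_l\in(Q)+I_\Gamma$. As $I_\Gamma$ is zero in degree $k$, the claim follows.

\emph{Step 2: a second recurrence.} For a finite set $Z\subset\bbc^{n+1}$, let $E^Z\subseteq E$ consist of the sequences all of whose terms vanish on $Z$.
If $|Z|<h(r)$, some non-zero $Q\in S_r$ vanishes on $Z$. By Step 1,
\begin{equation}\label{eqncodimZ}
\codim E^Z=O(\eps jp)\qquad\text{if }|Z|<h(r).
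\end{equation}
Among the sets with $|Z|<h(r)$ and $\codim E_M^Z\geq\rho|Z|$, choose one of maximal cardinality.
Since $\rho\,(h(r)-1)\gg jp$ and $\eps$ is small, \eqref{eqncodimZ} shows that $|Z|<h(r)-1$.
By maximality, the evaluation map $E_M^Z\to\bbc^M$ at any further point has rank less than $\rho$.

So the matrix whose rows form a basis of $E_M^Z$ has rank less than $\rho$ over the field $\mathbb K=\bbc(x_1,\dots,x_{n+1})$.
Its first $\rho$ columns are linearly dependent. In other words, there is $0\neq\Phi\in\mathbb K[\lambda]$ of degree less than $\rho$
with $(\Phi(\sigma)P)_0=0$ for all $P\in E_M^Z$.

Put $E'=E_{2M}^Z$. By \eqref{eqncodimZ},
\begin{equation}\label{eqndimE'}
\dim E'\geq(1-O(\eps))\,jp>0.
\end{equation}
Any $M$ consecutive terms of $P\in E'$ form an element of $E_M^Z$. Hence $(\Phi(\sigma)P)_l=0$ for $0\leq l\leq M$.
Consequently $P_0,\dots,P_M$ are the first terms of a unique infinite sequence $\widetilde P$ in $\mathbb K$ with $\Phi(\sigma)\widetilde P=0$.

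\emph{Step 3: the degrees of its coefficients.} For $0\neq\Psi\in\mathbb K[\lambda]$, let $\hgt\Psi$ be the least $a$
such that some non-zero $\mathbb K$-multiple of $\Psi$ lies in $S_a[\lambda]$. If $\lambda_i$ are the roots of $\Psi$, with multiplicities, then Gauss' lemma gives
\begin{equation}\label{eqnheight}
\hgt\Psi=\sum_\pi\deg\pi\sum_i\max(0,-\ord_\pi\lambda_i).
\end{equation}
Here $\pi$ runs over the prime divisors of $\bbp^{n+1}$, and $\ord_\pi$ is extended in any way to $\overline{\mathbb K}$.

Now let $\Psi$ be the monic polynomial of least degree with $\Psi(\sigma)\widetilde P=0$ for all $P\in E'$.
Its degree $\delta$ satisfies $1\leq\delta<\rho$.
It has only finitely many monic divisors, and $E'$ is not a finite union of proper subspaces. So $\Psi$ is the minimal polynomial of a single $\widetilde P$.
For this $P$, consider the Hankel matrices $\mathcal H_l=(\widetilde P_{l+i+i'})_{0\leq i,i'<\delta}$.
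Minimality gives $\det\mathcal H_0\neq0$, and $\mathcal H_l\mathcal H_0^{-1}$ is the $l$-th power of the companion matrix of $\Psi$. Thus
$$\det(\lambda\mathcal H_0-\mathcal H_l)=\det\mathcal H_0\cdot\prod_i(\lambda-\lambda_i^l).$$
For $l=M-2\rho$ the left side lies in $S_{\delta k}[\lambda]$. By \eqref{eqnheight} we get $(M-2\rho)\hgt\Psi\leq\rho d$.

By \eqref{eqnheight} again, the square-free part of $\Psi$ has height at most $\hgt\Psi$.
Clearing its denominators, we obtain a square-free $\psi\in S_a[\lambda]$ with
$$a\leq\frac{\rho d}{M-2\rho}\leq\frac{\eps d}{6j^2\rho}.$$
Since $\Psi$ divides $\psi^\rho$ and $j+\rho^2\leq M$, we have
\begin{equation}\label{eqnpsi}
(\psi(\sigma)^\rho P)_l=0\qquad\text{for all }P\in E'\text{ and }0\leq l<j.
\end{equation}

\emph{Step 4: comparison of the two recurrences.} Let $P\in E'$ and $q\in\Gamma$.
The numbers $P_l(q)$ are the first $2M$ terms of an infinite sequence $P(q)$ annihilated by $(\sigma-v(q))^j$.
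The sequence $\psi_q(\sigma)^\rho P(q)$ satisfies the same recurrence, and its first $j$ terms vanish by \eqref{eqnpsi}. So it is zero.
Therefore either $P(q)=0$ or $\psi_q(v(q))=0$.

Let $G$, $\Theta$ and $a'\leq\eps d$ be given by Lemma \ref{lemmajordan}. In both cases we get $\Theta_q(\sigma)P(q)=G(q)v(q)P(q)$.
As $j+\deg_\lambda\Theta<2M$, this means that
$$v\,GP_l=(\Theta(\sigma)P)_l\quad\text{on }\Gamma,\qquad0\leq l<j,$$
where the right side is an element of $S_{k+a'}$.
Multiply by $x_1\partial_1F$ and homogenize. By \eqref{eqnIGamma} we obtain $\dot F\,GP_l\in J$, that is, $GP_l\in I_{k+a'}$.

A sequence in $E'$ is determined by its first $j$ terms. So by \eqref{eqndimE'} there is an $l<j$
for which the terms $P_l$ fill a subspace of $S_k$ of dimension at least $(1-O(\eps))p$. Together with \eqref{eqnhilbert}, this gives
\begin{equation}\label{eqnsmallrank}
\dim(S/I)_{k+a'}=O(\eps d^{n+1}).
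\end{equation}

\emph{Step 5: conclusion.} The socle degree of $S/I$ is $(n+1)d-2n-4$, which is at least $k+a'+d/2$.
Any degree $e\leq k+a'$ can be raised to $k+a'$ in $O(1)$ steps of size at most $d/(2n+4)$.
Applying Lemma \ref{lemmagorenstein} at each step, we deduce from \eqref{eqnsmallrank} that $\dim(S/I)_e=O(\eps d^{n+1})$ for all $e\leq k+a'$.
Since $h(e)\gg e^{n+1}$, it follows that $I_e\neq0$ for some $e=O\big(\eps^{1/(n+1)}d\big)$.
\end{proof}

\subsection{Lower bound for the degree of such a form}\label{sectionlarge}
We return to homogeneous coordinates and let $t$ vary.

\begin{proposition}\label{proplarge}
Suppose that the family is non-isotrivial, and that the entries of a normalized period matrix lie in a $\bbc$-vector space of functions of dimension $\nu\geq1$.
If $I_{e_0}\neq0$ for all $t\in\Delta$, then $e_0\gg d/\nu^2$.
\end{proposition}
\begin{proof}
We work over the field $K$ of meromorphic functions on $\Delta$. In this proof $S$, $J$ and $I$ denote the corresponding objects over $K$,
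and dimensions are taken over $K$. The graded pieces of the Jacobian rings form vector bundles on $\Delta$, so the hypothesis gives $I_{e_0}\neq0$ over $K$.

Let $Q\in I$ be a non-zero form of least degree $e$. Then $e\leq e_0$, and $e\geq1$ because the family is non-isotrivial. Write
\begin{equation}\label{eqnQ}
Q\dot F=\sum_iA_i\,\partial_iF,\qquad A_i\in S_{e+1}.
\end{equation}
By minimality, $Q,A_0,\dots,A_{n+1}$ have no common factor.
Put $l=2\nu+1$. We may assume that $le\leq d/8$, since otherwise there is nothing to prove.

\emph{Step 1: $\dim(I_k/QS_{k-e})=O(e^{n+1})$.}
The $\partial_iF$ form a regular sequence, so their syzygies are generated by the Koszul relations.
For $P\in I_k$ there are thus unique $B_i\in S_{k+1}$ with $P\dot F=\sum B_i\partial_iF$.
Then $(QB_i-PA_i)_i$ is a syzygy with entries of degree $k+e+1$, and the space of such syzygies has dimension at most $\binom{n+2}2h(e-n)=O(e^{n+1})$.
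If this syzygy is zero, then $Q$ divides every $PA_i$, hence divides $P$. This proves the assertion.

\emph{Step 2: the flat part.} Let $U\subseteq S_k$ be the subspace of those $P$ for which every $\nabla^iP$ is a section of $H^{n,0}$.
It is stable under $\nabla$ and contained in $I_k$.

We first show that it suffices to check this condition for $i\leq\nu$.
Write $P=(\xi,\Omega\xi)$ with $\xi\in H'\otimes K$. By the Leibniz rule, $\nabla P,\dots,\nabla^iP$ are sections of $H^{n,0}$
if and only if $\Omega^{(1)}\xi=\dots=\Omega^{(i)}\xi=0$.
The entries of $\Omega^{(1)}$ satisfy a common monic linear differential equation of order at most $\nu$ over $K$.
So all higher derivatives of $\Omega$ are $K$-linear combinations of $\Omega^{(1)},\dots,\Omega^{(\nu)}$, as required.

Now define a differential operator on rational functions by
$$\mathcal DP=\dot P-\sum_i\partial_i\Big(\frac{PA_i}Q\Big).$$
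By \eqref{eqnGM} and \eqref{eqnQ}, $\nabla P=\mathcal DP$ whenever $P\in QS_{k-e}$.
The operator $\mathcal D$ maps $Q^aS$ into $Q^{a-2}S$. So if $P\in S_k$ is divisible by $Q^{2\nu}$, then $\nabla^iP=\mathcal D^iP\in S_k$ for $i\leq\nu$. Hence
\begin{equation}\label{eqnidealinU}
Q^{2\nu}S_{k-2\nu e}\subseteq U.
\end{equation}

Let $U_i$ be the $K$-subspace of those $P\in U$ for which $P,\nabla P,\dots,\nabla^{i-1}P$ are divisible by $Q$.
The map $\nabla^i$ induces a $K$-linear injection $U_i/U_{i+1}\to I_k/QS_{k-e}$. By Step 1,
\begin{equation}\label{eqncodimU}
\dim U/U_l=O(l\,e^{n+1}).
\end{equation}
For $P\in U_l$, the rational function $\mathcal D^lP=\nabla^lP$ is a polynomial.

\emph{Step 3: a commutator.} Let $A=\sum A_i\partial_i$. We claim that for general linear forms $\ell_0,\ell_1$ with complex coefficients,
both $\ell_0$ and $W=\ell_0A(\ell_1)-\ell_1A(\ell_0)$ are coprime to $Q$.
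If not, some irreducible factor $\pi$ of $Q$ divides $x_aA_i-x_iA_a$ for all $a$ and $i$. By \eqref{eqnQ} and Euler's formula,
$$x_aQ\dot F-d\,A_aF=\sum_i(x_aA_i-x_iA_a)\,\partial_iF,$$
so $\pi$ divides $A_aF$ for every $a$. But $F$ is irreducible of degree $d>e$. So $\pi$ divides every $A_a$, a contradiction.

Fix such $\ell_0,\ell_1$ and put $y=\ell_1/\ell_0$. The commutator $[\mathcal D,y]$ is multiplication by $-W/(\ell_0^2Q)$.
Taking the $l$-fold commutator of $\mathcal D^l$ with $y$, we get for every rational function $\phi$ that
\begin{equation}\label{eqncommutator}
\sum_{i=0}^l\binom li(-y)^{l-i}\,\mathcal D^l(y^i\phi)=l!\,\Big(\frac{-W}{\ell_0^2Q}\Big)^l\phi.
\end{equation}
Put $k'=k-2\nu e-l$. Let $V\subseteq S_{k'}$ be the space of those $P$ with $\ell_0^{l-i}\ell_1^iQ^{2\nu}P\in U_l$ for $0\leq i\leq l$.
By \eqref{eqnidealinU} and \eqref{eqncodimU}, $V$ has codimension $O(l^2e^{n+1})$ in $S_{k'}$.

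For $P\in V$, take $\phi=\ell_0^lQ^{2\nu}P$ in \eqref{eqncommutator}.
The left side has poles only along $\ell_0=0$, while the right side is $\pm\,l!\,W^lP/(\ell_0^lQ)$. Hence $Q$ divides $P$, and $V\subseteq QS_{k'-e}$.
Since $k'-e\geq d/2$, we conclude from \eqref{eqnhilbert} that
$$e\,d^n\ll h(k')-h(k'-e)\leq\codim V\ll l^2e^{n+1}.$$
Thus $(d/e)^n\ll\nu^2$, and so $e_0\geq e\gg d/\nu^2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm3}}\label{sectionpf}
The entries of $\Omega$ lie in a space of functions of dimension $1\leq\nu\leq(m+1)^n$.
Put $\eps=\eps_0\,\nu^{-2(n+1)}$, where $\eps_0>0$ is a small constant depending only on $n$.
Shrink the disc and choose $L$ and $j$ as in Lemma \ref{lemmafolner}. Define $\rho$ and $M$ as in Proposition \ref{propsmall}.
Then $1/\eps$, $j$ and $M$ are all bounded by $(2m)^{O(m)}$.

Suppose that $d>(2m)^{Cm}$, where $C$ is sufficiently large in terms of $n$ and $\eps_0$.
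Then $d\geq1/\eps$, and the error term in Proposition \ref{proplimit} for sequences of length $2M$ is at most $\eps jp$.
So at every point of the disc we have
$$\dim E_{2M}\geq(1-2\eps)jp.$$
By Proposition \ref{propsmall}, there is an integer
$$e_0\ll\eps^{1/(n+1)}d=\eps_0^{1/(n+1)}\,d/\nu^2$$
such that $I_{e_0}\neq0$ for every $t$. On the other hand, $e_0\gg d/\nu^2$ by Proposition \ref{proplarge}.
The constants in these two estimates do not depend on $\eps_0$, so they contradict each other when $\eps_0$ is small enough.
\qed

\section{Shimura families and singular fibers}\label{sectionglobal}
We now pass to algebraic families. Let $C\geq 1$ be the constant of Theorem \ref{thm3}, and fix an integer $d_0(n)>\max(2^C,16)$.

We recall the structure of $D_f$ from \cite{An92} and \cite[\S\,III.A]{GGK}.
At each point of $B$, the complex Lie algebra $\mathfrak g$ of $G_f$ is a direct sum of Hodge components $\mathfrak g^{-i,i}\subseteq\mathrm{End}(H)$.
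The manifold $D_f$ is open in the $G_f(\bbc)$-orbit of the Hodge filtration $\mathrm{Fil}$ at that point.
Put $\mathfrak g^-=\bigoplus_{i>0}\mathfrak g^{-i,i}$. Then $\zeta\mapsto\exp(\zeta)\,\mathrm{Fil}$ identifies a neighborhood of $0$ in $\mathfrak g^-$
with a neighborhood of $\mathrm{Fil}$ in $D_f$.
With respect to $H'=H^{n,0}$ and $H''=\bigoplus_{q>0}H^{n-q,q}$, the normalized period matrix of $\exp(\zeta)\,\mathrm{Fil}$ is
\begin{equation}\label{eqnexp}
\Omega=\sum_{i=1}^n\frac{\zeta^i}{i!}\bigg|_{H'}.
\end{equation}

\begin{proof}[Proof of Theorem {\rm\ref{thm2}}]
Choose a small disc in $B$ over which $f$ is non-isotrivial.
By \eqref{eqnexp}, Theorem \ref{thm3} applies with $m=\max(1,\dim D_f)$, the functions $\zeta_i$ being the coordinates of $\zeta(t)\in\mathfrak g^-$.
Thus $\log d\leq Cm\log(2m)$. Since $d>2^C$, we have $m\geq2$, so $m=\dim D_f$, and $m\gg\log d/\log\log d$.
Finally, $\dim D_f=\dim\mathfrak g^-\leq\dim G_f$.
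\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{thm1}}]
Let $f$ be a non-isotrivial Shimura family with $d\geq d_0(n)$. Choose a point at which the period map to $D_f$ is a submersion, so that it has a local holomorphic section.
By Theorem \ref{thm2} there is a non-zero $\zeta\in\mathfrak g^-$.
The section lifts the arc $t\mapsto\exp(t\zeta)\,\mathrm{Fil}$ to a holomorphic map from a disc to $B$.
The induced family is non-isotrivial, because its period map is not constant.
By \eqref{eqnexp}, its normalized period matrix is polynomial of degree at most $n$ in $t$.
Theorem \ref{thm3} with $m=1$ gives $d\leq2^C$, a contradiction.
\end{proof}

For the first application, let $f:X\to B$ be a semi-stable family over a smooth projective curve of genus $b$, which over a Zariski open subset is a family
of smooth hypersurfaces of degree $d$ in $\bbp^{n+1}$.
Let $\Sigma\subset B$ be the set of points around which the monodromy on $H$ is infinite, and put $s_{nc}=|\Sigma|$.
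For $n=1$ this is the number of fibers with non-compact Jacobians.
By Fujita's decomposition (cf. \cite{CD17}), $f_*\omega_{X/B}=\mathcal A\oplus\mathcal U$, where $\mathcal A$ is ample and $\mathcal U$ is flat for the Gauss--Manin connection.

\begin{corollary}\label{corarakelov}
If $f$ is non-isotrivial and $d\geq d_0(n)$, then $\mathcal A\neq0$ and
$$\frac{\deg\mathcal A}{\rk\mathcal A}<\frac n2\,(2b-2+s_{nc}).$$
In particular, $s_{nc}\geq4$ if $B=\bbp^1$ and $n=2$.
\end{corollary}
\begin{proof}
If $\mathcal A=0$, the period matrix is constant, contrary to Theorem \ref{thm3}.
The weak inequality and the description of its equality case are due to Viehweg and Zuo \cite{VZ04,VZ06}; we recall the argument.

The local monodromies are unipotent, so the variation of Hodge structure extends to $B\setminus\Sigma$.
Its logarithmic Higgs bundle $\bigoplus\mathcal E^{n-q,q}$ is polystable of degree zero \cite{Si90}, and $\mathcal E^{n,0}=f_*\omega_{X/B}$.
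Put $\mathcal T=T_B(-\log\Sigma)$ and $\chi=2b-2+s_{nc}$.
Let $\mathcal A_0\subseteq\mathcal A$ be the maximal destabilizing subbundle, of slope $\mu>0$.
Let $\mathcal A_q$ be the image of $\mathcal A_0\otimes\mathcal T^q$ in $\mathcal E^{n-q,q}$, and let $r_q$ be its rank.
Then $\bigoplus\mathcal A_q$ is a Higgs subsheaf, so
$$0\geq\sum_{q=0}^n\deg\mathcal A_q\geq\sum_{q=0}^nr_q(\mu-q\chi).$$
Thus $\chi>0$. Since $r_0\geq\dots\geq r_n$, we get $\mu\leq n\chi/2$, with equality only if all $r_q$ are equal.

Suppose that the asserted inequality fails. Then $\mathcal A_0=\mathcal A$, and $\bigoplus\mathcal A_q=\bigoplus\mathcal A\otimes\mathcal T^q$ has degree zero.
So it is a direct summand, and corresponds to a subvariation $\mathbb W$.
The same reasoning applies to every subbundle of $\mathcal A$ of slope $\mu$, so $\mathcal A$ is polystable.
After a finite \'etale cover of $B\setminus\Sigma$ we may assume that $\chi$ is even.
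The theorem of Narasimhan--Seshadri and Simpson's correspondence then give $\mathbb W\cong\mathrm{Sym}^n\mathbb L\otimes\mathbb T$,
where $\mathbb L$ is a uniformizing variation of rank two and $\mathbb T$ is unitary.
On the upper half plane, with coordinate $z$, the bundle $\mathcal A$ has a frame $(e_1+ze_2)^n\otimes\xi_a$ with $e_1,e_2,\xi_a$ flat, and $\mathcal U$ has a flat frame.
Hence there is a normalized period matrix which is polynomial of degree at most $n$ in $z$. This contradicts Theorem \ref{thm3} with $m=1$.

For the last assertion, note that an ample bundle on $\bbp^1$ has slope at least one.
\end{proof}

A hypersurface has complex multiplication if the Mumford--Tate group of its primitive cohomology is commutative.
The Andr\'e--Oort conjecture for variations of Hodge structure (\cite{GGK}, \cite[Conjecture 5.2]{Kl17}) predicts
that a family in which such fibers are Zariski dense is a Shimura family.

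\begin{corollary}\label{corcm}
Assume this conjecture, and let $d\geq d_0(n)$. Then, up to projective equivalence,
only finitely many smooth hypersurfaces of degree $d$ in $\bbp^{n+1}$ have complex multiplication.
\end{corollary}
\begin{proof}
Consider the Zariski closure of the set of these hypersurfaces in the space of all smooth ones.
Over the smooth locus of each irreducible component, the universal family is a Shimura family, hence isotrivial by Theorem \ref{thm1}.
The $\mathrm{PGL}_{n+2}$-orbits in this space are closed, since they all have the same dimension. So each of the finitely many components lies in a single orbit.
\end{proof}

\end{document}
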